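\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\CP{{\mathbb{CP}^2}}
\newcommand\CPb{{\overline{\mathbb{CP}}{}^2}}
\newcommand\Area{\operatorname{Area}}
\newcommand\vol{\operatorname{vol}}

\begin{document}
\title[Entropy on almost complex $4$-manifolds]{On the entropy of automorphisms of almost complex $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By results of M. Gromov \cite{gromov} and Y. Yomdin \cite{yomdin}, the topological entropy of an automorphism of a compact K\"ahler surface is the logarithm of its spectral radius on the second cohomology group. Very few compact complex surfaces have automorphisms of positive entropy (see S. Cantat \cite{cantat}). We decide which of these two facts depends on integrability. We prove that the entropy formula holds on every compact almost complex $4$-manifold, with no symplectic assumption. On the other hand, we construct automorphisms of positive entropy on almost complex $4$-manifolds which are neither complex nor symplectic.
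\end{abstract}

\maketitle

\section*{Introduction}
Let $X$ be a compact K\"ahler surface and let $f$ be an automorphism of $X$. Denote by $h(f)$ the topological entropy of $f$ and by $\lambda(f)$ the spectral radius of $f^*$ on $H^2(X;\R)$. The Gromov--Yomdin Theorem asserts that
$$
h(f)=\log\lambda(f)\,.
$$
The inequality $h(f)\geq\log\lambda(f)$ was proved by Y. Yomdin \cite{yomdin} for all smooth maps. The opposite one is due to M. Gromov \cite{gromov} (see also \cite{newhouse}), and it rests on the fact that a K\"ahler form computes volumes in cohomology.

In \cite{cantat}, S. Cantat used the Enriques--Kodaira classification to show that a compact complex surface with an automorphism of positive entropy is K\"ahler, so that the formula holds on all compact complex surfaces. More precisely, such a surface is bimeromorphic to a torus, a K3 surface or an Enriques surface, or else it is a blow-up of $\CP$ at ten or more points. Examples on K3 surfaces and on rational surfaces were given by C. McMullen \cite{mcmullen-k3}, \cite{mcmullen-rational} and by E. Bedford and K. Kim \cite{bedford-kim}. For a survey see \cite{cantat-survey}. For smooth maps which attain Yomdin's bound see e.g. \cite{wang-wilkinson}.

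Part of the theory of maps between complex surfaces has been extended to almost complex $4$-manifolds by W. Zhang \cite{zhang}. However, these manifolds have no classification. In general they carry no taming symplectic form, and their positive currents have no local potentials.
\smallskip

This leads to two questions about an automorphism $f$ of an arbitrary compact almost complex $4$-manifold $(X,J)$. Is it still true that $h(f)=\log\lambda(f)$? If $h(f)>0$, does $X$ belong to Cantat's list? We show that the first answer is yes and the second is no. We are not aware of an earlier answer to either of them.

Section \ref{preliminaries} collects the facts from smooth dynamics that we need. They provide two $J$-holomorphic disks whose iterates under $f^n$ and $f^{-n}$ meet in roughly $e^{2nh(f)}$ points, as in the work of E. Bedford, M. Lyubich and J. Smillie \cite{bls}. The problem is to detect these points in cohomology, although the disks have boundary. In section \ref{intersections} we average the intersection number over small displacements of one disk. The displacements are not holomorphic and they create negative intersections. Lemma \ref{average} bounds these by the density of one of the disks, and Proposition \ref{decay} shows that the dynamics makes this density exponentially small relative to the growth of area.

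The entropy formula, Theorem \ref{formula}, follows in section \ref{entropy}. For integrable $J$ this gives a proof which does not use the classification of surfaces. As an application, Corollary \ref{topology} says that the bound of ten points holds for every almost complex structure.

In section \ref{nijenhuis} we show that positive entropy does force some integrability. By Theorem \ref{flat}, the Nijenhuis tensor vanishes to infinite order along the stable and unstable manifolds of any ergodic measure of positive entropy, unless the measure is of an exceptional kind. We have not been able to exclude the exceptional measures. For this reason we do not know whether a real analytic $J$ with an automorphism of positive entropy is always integrable.

For smooth $J$ this is false, as we see in section \ref{examples}. Theorem \ref{realization} says that, for $b$ large, the connected sum $a\CP\#b\CPb$ has an almost complex structure with an automorphism of positive entropy as soon as it has an almost complex structure at all. For $a>1$ these manifolds are not symplectic, so the generality of Theorem \ref{formula} is really needed.

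\section{Preliminaries}\label{preliminaries}
Throughout, $X$ is a compact connected $4$-manifold without boundary, oriented by a smooth almost complex structure $J$. We fix a $J$-Hermitian metric, whose fundamental form $\omega$ need not be closed. An {\em automorphism} is a smooth diffeomorphism $f$ of $X$ such that $df\circ J=J\circ df$. We set $\lambda(f)=1$ if $H^2(X;\R)=0$. Since $f^*$ preserves the intersection form, $\lambda(f)=\lambda(f^{-1})\geq1$. We also have $h(f)=h(f^{-1})$.

\subsection{Entropy and Lyapunov exponents}
We will use the following results on a $\mathcal C^\infty$ diffeomorphism $f$ of a compact manifold.
\begin{itemize}
\item (Yomdin \cite{yomdin}.) We have $\log\lambda(f)\leq h(f)$, and for every smooth map $u$ from a closed disk
$$
\limsup_{n\to\infty}\tfrac1n\log\Area(f^n\circ u)\leq h(f)\,.
$$
\item (Ruelle \cite{ruelle}.) The entropy $h_\mu(f)$ of an ergodic probability measure $\mu$ is at most the sum of its positive Lyapunov exponents, counted with multiplicity.
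\item (Katok \cite{katok}; see \cite{acw} for this formulation.) If $\mu$ is ergodic, has no zero exponent and $h_\mu(f)>c>0$, then $f$ has a {\em horseshoe} of entropy greater than $c$. This is a locally maximal hyperbolic set on which $f$ is conjugate to a transitive subshift of finite type.
\end{itemize}
Now let $f$ be an automorphism of $(X,J)$ and let $\mu$ be ergodic with $h_\mu(f)>0$. The Oseledets subspaces are $J$-invariant. By Ruelle's inequality for $f$ and $f^{-1}$ there is a positive and a negative exponent. Hence there are exactly two exponents $\chi^u>0>\chi^s$, and the corresponding subspaces $E^u$, $E^s$ are complex lines. In particular Katok's Theorem applies to $\mu$.

\subsection{Weighted disks}
Let $\D\subset\C$ be the unit disk.
\begin{definition}
A {\em weighted disk} is a pair $S=(u,\psi)$, where $u:\overline\D\to X$ is a smooth $J$-holomorphic embedding and $\psi:\D\to[0,1]$ is a smooth function with compact support.
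\end{definition}
For a $2$-form $\eta$ we write $\langle S,\eta\rangle=\int_\D\psi\,u^*\eta$. We denote by $|S|$ the measure $u_*(\psi\,u^*\omega)$ on $X$ and we set
$$
A(S)=|S|(X)\,,\qquad \ell(S)=\int_\D|d\psi|\,|du|\,dx\,dy\,,\qquad
\Theta(S,r)=\sup_{x\in X}\frac{|S|(B(x,r))}{r^2}\,,
$$
where $|du|$ is the conformal factor of $u$. By Stokes' Theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{stokes}
|\langle S,d\gamma\rangle|\leq\ell(S)\,\|\gamma\|_\infty\,,\qquad
\ell(S)\leq\|d\psi\|_{L^2}\Area(u)^{1/2}\,.
\end{equation}
The second estimate is the length-area inequality of Ahlfors. If $f$ is an automorphism, then $fS=(f\circ u,\psi)$ is again a weighted disk. So Yomdin's Theorem gives, for each $a>e^{h(f)}$, a constant $C$ such that
\begin{equation}\label{growth}
A(f^{\pm n}S)\leq Ca^n\,,\qquad \ell(f^{\pm n}S)\leq Ca^{n/2}\,,\qquad n\geq0\,.
\end{equation}

\begin{lemma}\label{horseshoe}
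Let $f$ be an automorphism with entropy $h$ and let $0<\epsilon<h$. There are weighted disks $S=(u,\psi)$, $T=(u',\psi')$, an integer $m\geq1$ and a $\mathcal C^1$-neighborhood $\mathcal U$ of the identity of $X$ with the following property. If $n$ is a large multiple of $m$ and $\varphi\in\mathcal U$, then $f^n\circ u$ and $\varphi\circ f^{-n}\circ u'$ have at least $e^{2n(h-\epsilon)}$ positive transverse intersections $(z,z')$ with $\psi(z)=\psi'(z')=1$.
\end{lemma}
\begin{proof}
By the variational principle and Katok's Theorem there is a horseshoe of entropy greater than $h-\epsilon$. Passing to one of its mixing components, we find $m$ and a locally maximal hyperbolic set $\Lambda$ of $f^m$, containing a fixed point $p$ of $f^m$, on which $f^m$ is a mixing subshift of finite type with entropy greater than $m(h-\epsilon)$.

The tangent spaces of the unstable manifold $W^u(p)$ consist of the vectors $v$ with $|df^{-n}v|\to0$, so they are $J$-invariant. The same holds for $W^s(p)$. Neither manifold is a point, because $\Lambda$ has positive entropy. Thus both are $J$-holomorphic curves diffeomorphic to $\R^2$, and they meet positively at $p$.

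We use the local manifolds $W^u_\sigma(x)$, $W^s_\sigma(x)$, $x\in\Lambda$, for an adapted metric (see \cite{katok-hasselblatt}). Take $\sigma$ so small that $W^u_{2\sigma}(x)\cap W^s_{2\sigma}(y)$ has at most one point for all $x,y\in\Lambda$. Local manifolds vary continuously in the $\mathcal C^1$ topology. Hence there are $\sigma'<\sigma/2$ and $\mathcal U$ such that $W^u_\sigma(x)$ and $\varphi(W^s_\sigma(y))$ have a positive transverse intersection whenever $\varphi\in\mathcal U$ and $x,y\in\Lambda$ are within $\sigma'$ of $p$.

For $n$ a multiple of $m$, let
$$
E_n=\{x\in\Lambda\cap W^s_{\sigma'}(p)\,\,\vert\,\, f^{-n}x\in W^u_{\sigma'}(p)\}\,.
$$
This set contains all admissible sequences which agree with that of $p$ outside a certain window of length $n/m-c$, where $c$ does not depend on $n$. So $\#E_n\geq e^{n(h-\epsilon)}$ for large $n$. The disks $W^u_\sigma(x)$, $x\in E_n$, are pairwise disjoint by the choice of $\sigma$, and for large $n$ they lie in $f^n(W^u_\sigma(p))$. In the same way, $f^{-n}(W^s_\sigma(p))$ contains at least $e^{n(h-\epsilon)}$ disjoint disks $W^s_\sigma(y)$ with $y\in\Lambda$ within $\sigma'$ of $p$. It remains to take weighted disks in $W^u(p)$ and $W^s(p)$ whose weights are $1$ on $W^u_\sigma(p)$ and $W^s_\sigma(p)$, respectively.
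\end{proof}

\section{Intersections of holomorphic disks}\label{intersections}
\subsection{Densities}
We start with a version, at a positive scale, of the invariance of Lelong numbers. The proof follows the comparison argument of J.-P. Demailly \cite{demailly}. It is essential that $C_0$ does not depend on $F$.

\begin{lemma}\label{density}
There is a constant $C_0\geq1$ with the following property. For every automorphism $F$ there are $K\geq2$, $r_0>0$ and $C_F$ such that
$$
\Theta(FS,r)\leq C_0\,\Theta(S,Kr)+C_F\,\frac{\ell(S)}{r}
$$
for all weighted disks $S$ and all $0<r\leq r_0$.
\end{lemma}
\begin{proof}
Let $L\geq1$ be a Lipschitz constant for $F$ and $F^{-1}$. Fix $x\in X$ and put $y=F(x)$. We use normal coordinates at $x$ and $y$, given by unitary frames. If $J_0$ is the standard structure of $\C^2$, then, uniformly in $x$,
$$
J=J_0+O(|z|)\,,\qquad F(z)=Mz+O(|z|^2)\,,\qquad dF=M+O(|z|)\,,
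$$
where $M\in GL(2,\C)$ and $\|M^{\pm1}\|\leq L$.

Consider the plurisubharmonic functions on $\C^2$
$$
v_1=\log(1+|Mw|^2)\,,\qquad v_2=2\log\frac{1+|w|^2}{1+4L^2}-1\,.
$$
We have $v_2\leq v_1-1$ for $|w|\leq2L$, and $v_2\geq v_1+1$ for $|w|\geq R$, where $R>2L$ depends only on $L$. Fix a smooth convex function $\beta$ with $\beta(s)=|s|/2$ for $|s|\geq1$. The regularized maximum
$$
v=\tfrac12(v_1+v_2)+\beta(v_1-v_2)
$$
is smooth and plurisubharmonic. Let $\kappa$ be a cut-off function, equal to $1$ on $\{|w|\leq R\}$ and supported in $\{|w|<2R\}$, with $|d\kappa|\leq2/R$. Put $\gamma=\kappa\,d^cv$ and $\theta=d\gamma$, where $dd^c=i\partial\overline\partial$ refers to $J_0$. There are absolute constants $c_1,C_1>0$ such that, for every vector $e$,
\begin{align*}
\theta(e,J_0e)&\geq c_1|Me|^2 &&\text{on }\{|Mw|\leq2\}\,,\\
\theta(e,J_0e)&\geq-C_1R^{-2}|e|^2 &&\text{on }\C^2\,.
\end{align*}
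Indeed, $\theta=dd^cv_1$ on the first set, $\theta\geq0$ for $|w|\leq R$, and $\theta=d(\kappa\,d^cv_2)$ for $|w|\geq R$.

Let $\gamma_r$, $\theta_r$ be the pull-backs of $\gamma$, $\theta$ by $z\mapsto z/r$. We view them as forms on $X$ supported in $B(x,2Rr)$. With constants depending on $F$, we have $|\gamma_r|=O(r^{-1})$ and $|\theta_r|=O(r^{-2})$. Hence, for a unit vector $e$,
$$
\theta_r(e,Je)=\theta_r(e,J_0e)+O(r^{-1})\,.
$$
If $r$ is small and $F(z)\in B(y,r)$, then $|z|\leq Lr$ and so $|Mz|\leq2r$. Therefore, when $r\leq r_0$ with $r_0$ small enough,
\begin{align*}
\theta_r(e,Je)&\geq\tfrac12c_1r^{-2}|dF(e)|^2 &&\text{on }F^{-1}(B(y,r))\,,\\
\theta_r(e,Je)&\geq-2C_1(Rr)^{-2} &&\text{on }B(x,2Rr)\,.
\end{align*}
We integrate these inequalities over $S$. Since $F$ multiplies the area of the complex line through $e$ by $|dF(e)|^2$, we get
$$
\frac{c_1}{2}\,\frac{|FS|(B(y,r))}{r^2}-8C_1\Theta(S,2Rr)\leq\langle S,d\gamma_r\rangle\leq\ell(S)\,\|\gamma_r\|_\infty\,.
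$$
The lemma follows, with $K=2R$ and $C_0=\max\{1,16C_1/c_1\}$.
\end{proof}

\begin{prop}\label{decay}
Let $f$ be an automorphism with entropy $h>0$. There are $\delta>0$ and a sequence $r_n\to0$ such that, for every weighted disk $S$ and every $a>e^h$,
$$
\Theta(f^nS,r_n)+r_n^{-4}a^{n/2}\leq Ce^{-\delta n}a^n\,,\qquad n\geq0\,.
$$
The constant $C$ may depend on $S$ and $a$, but $\delta$ and $r_n$ do not.
\end{prop}
\begin{proof}
Choose $k$ with $C_0e^{-kh}\leq1/2$, and let $K$, $r_0$ be given by Lemma \ref{density} for $F=f^k$. Suppose that $jk\leq n$. Applying the lemma $j$ times, and then \eqref{growth}, we obtain
\begin{align*}
\Theta(f^nS,r_0K^{-j})&\leq C_0^j\,\Theta(f^{n-jk}S,r_0)+C_F\sum_{i=0}^{j-1}C_0^i\,\frac{K^{j-i}}{r_0}\,\ell(f^{n-(i+1)k}S)\\
&\leq C\,2^{-j}a^n+C\,(2C_0K)^ja^{n/2}\,.
\end{align*}
For the first term we used $\Theta(\cdot,r_0)\leq r_0^{-2}A(\cdot)$. Now fix $0<\alpha\leq1/k$ with $(4C_0K^4)^\alpha\leq e^{h/2}$, and take $j=\lfloor\alpha n\rfloor$ and $r_n=r_0K^{-j}$. Both $(2C_0K)^j$ and $K^{4j}$ are at most $2^{-j}a^{n/2}$. This gives the statement with $\delta=\alpha\log2$.
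\end{proof}

\subsection{Averaged intersection numbers}
Let $V_1,\ldots,V_N$ be vector fields which span $TX$ at every point. For $t\in\R^N$ let $\varphi_t$ be the time one map of $\sum t_iV_i$. After scaling the $V_i$, we may assume that $\varphi_t$ moves points by at most $|t|$. Let $\rho$ be a smooth probability density with compact support in the open unit ball of $\R^N$, and put $\rho_r(t)=r^{-N}\rho(t/r)$.

Let $S=(u,\psi)$ and $T=(u',\psi')$ be weighted disks. By Sard's Theorem, $u$ and $\varphi_t\circ u'$ are transverse for almost every small $t$. We denote by $I^+_t$ and $I^-_t$ the sums of $\psi(z)\psi'(z')$ over their positive and negative intersections $(z,z')$, respectively, and we set
$$
\mathcal I^\pm_r(S,T)=\int I^\pm_t\,\rho_r(t)\,dt\,.
$$
Finally, fix closed $2$-forms $\eta_i$ and $\eta_i'$ which represent two bases of $H^2(X;\R)$, dual to each other for the intersection form.

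\begin{lemma}\label{average}
There is a constant $C$ such that, for all small $r$ and all weighted disks $S$ and $T$,
\begin{enumerate}
\item[i)] $\mathcal I^-_r(S,T)\leq C\,\Theta(S,r)A(T)$;
\item[ii)] $\big|\mathcal I^+_r(S,T)-\mathcal I^-_r(S,T)-\sum_i\langle S,\eta_i\rangle\langle T,\eta_i'\rangle\big|\leq Cr^{-4}\big(\ell(S)A(T)+A(S)\ell(T)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $t\mapsto\varphi_t(y)$ is a submersion near $t=0$, uniformly in $y$. Let $\nu_{x,y}$ be the measure on its fiber $\{t\,\vert\,\varphi_t(y)=x\}$ given by $(N-4)$-dimensional volume, multiplied by $\rho_r$ and divided by the normal Jacobian of the submersion. The mass of $\nu_{x,y}$ is at most $Cr^{-4}$, and it is zero unless $x\in B(y,r)$. Let $P_x$ and $Q_y$ be the unit tangent bivectors of $S$ and $T$. The coarea formula gives
\begin{equation}\label{crofton}
\mathcal I^\pm_r(S,T)=\iiint\big[\vol(P_x\wedge d\varphi_tQ_y)\big]_\pm\,d\nu_{x,y}(t)\,d|S|(x)\,d|T|(y)\,,
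\end{equation}
where $[\,\cdot\,]_\pm$ denote the positive and negative parts.

i) For $|t|\leq r$, the map $d\varphi_t$ differs by $O(r)$ from a complex linear isometry. Hence the unit bivector $Q$ in the direction of $d\varphi_tQ_y$ is within $O(r)$ of that of a complex line. The self-dual and anti-self-dual parts of a unit simple bivector both have length $1/\sqrt2$, and all complex lines at $x$ have the same self-dual part. Writing $P=P_x$, we get
$$
\vol(P\wedge Q)=\langle P^+,Q^+\rangle-\langle P^-,Q^-\rangle\geq\langle P^+,Q^+\rangle-\tfrac12=-\tfrac12|P^+-Q^+|^2\geq-Cr^2\,.
$$
By \eqref{crofton},
$$
\mathcal I^-_r(S,T)\leq Cr^{-2}\int|S|(B(y,r))\,d|T|(y)\leq C\,\Theta(S,r)A(T)\,.
$$

ii) Let $\tau_r$ be the average, with respect to $\rho_r(t)\,dt$, of the currents of integration on the graphs $\{(\varphi_t(y),y)\}\subset X\times X$. It is the fiber integral of $\rho_r(t)\,dt_1\wedge\cdots\wedge dt_N$ under the submersion $(t,y)\mapsto(\varphi_t(y),y)$. So $\tau_r$ is a smooth closed $4$-form, Poincar\'e dual to the diagonal, with $\|\tau_r\|_\infty\leq Cr^{-4}$. Furthermore,
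$$
\mathcal I^+_r(S,T)-\mathcal I^-_r(S,T)=\int_{\D\times\D}\psi(z)\psi'(z')\,(u\times u')^*\tau_r\,.
$$
By the K\"unneth formula the same class is represented by a fixed form $\tau$, which is the sum of $\sum_i\mathrm{pr}_1^*\eta_i\wedge\mathrm{pr}_2^*\eta_i'$ and of terms of degree at least $3$ on one factor. These last terms vanish on $\D\times\D$. If $G$ is the Green operator of $X\times X$, then $\tau_r-\tau=d\zeta_r$, where $\zeta_r=d^*G(\tau_r-\tau)$ satisfies $\|\zeta_r\|_\infty\leq Cr^{-4}$. We conclude by Stokes' Theorem on $\D\times\D$.
\end{proof}

\section{The entropy formula}\label{entropy}
We can now prove our main result.

\begin{theorem}\label{formula}
Let $f$ be an automorphism of a compact almost complex $4$-manifold. Then $h(f)=\log\lambda(f)$.
\end{theorem}
\begin{proof}
Write $h=h(f)$ and $\lambda=\lambda(f)$. By Yomdin's Theorem it is enough to show that $\lambda\geq e^h$, and we may assume $h>0$. Let $\delta$ and $r_n$ be as in Proposition \ref{decay}. Take
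$$
0<\epsilon<\min\{\delta/4,\,h/3\}\,,\qquad a=e^{h+\epsilon}\,.
$$
Let $S$, $T$ and $m$ be given by Lemma \ref{horseshoe}, and put $S_n=f^nS$ and $T_n=f^{-n}T$.

We first estimate the periods of these disks. There are a matrix $(m_{ij})$ of spectral radius $\lambda$ and $1$-forms $\gamma_i$ such that $f^*\eta_i=\sum_jm_{ij}\eta_j+d\gamma_i$. By \eqref{stokes} and \eqref{growth},
$$
\langle S_{n+1},\eta_i\rangle=\sum_jm_{ij}\langle S_n,\eta_j\rangle+O(a^{n/2})\,.
$$
Hence $\langle S_n,\eta_i\rangle=O(b^n)$ for every $b>\max\{\lambda,a^{1/2}\}$. The same argument for $f^{-1}$ gives $\langle T_n,\eta_i'\rangle=O(b^n)$. If $H^2(X;\R)=0$ there is nothing to estimate.

Now Lemma \ref{average}, together with \eqref{growth} and Proposition \ref{decay}, gives
$$
\mathcal I^+_{r_n}(S_n,T_n)\leq Cb^{2n}+C\big(\Theta(S_n,r_n)+r_n^{-4}a^{n/2}\big)a^n\leq Cb^{2n}+Ce^{-\delta n}a^{2n}\,.
$$
On the other hand, for large $n$ all the maps $\varphi_t$ with $|t|\leq r_n$ belong to the neighborhood $\mathcal U$ of Lemma \ref{horseshoe}. So, for large multiples $n$ of $m$,
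$$
e^{2n(h-\epsilon)}\leq\mathcal I^+_{r_n}(S_n,T_n)\leq Cb^{2n}+Ce^{2n(h+\epsilon)-\delta n}\,.
$$
Since $4\epsilon<\delta$, the last term is negligible, and therefore $b\geq e^{h-\epsilon}$. This shows that $\max\{\lambda,a^{1/2}\}\geq e^{h-\epsilon}$. Since $3\epsilon<h$, we have $a^{1/2}<e^{h-\epsilon}$. Thus $\lambda\geq e^{h-\epsilon}$, and we let $\epsilon\to0$.
\end{proof}

In particular, an automorphism has the least entropy among the smooth maps homotopic to it. The flow of an infinitesimal automorphism of $J$ has zero entropy. We also obtain the following restrictions.

\begin{cor}\label{topology}
Suppose that $(X,J)$ has an automorphism of positive entropy. Then
\begin{enumerate}
\item[i)] the intersection form of $X$ is indefinite and $b_2(X)\geq3$;
\item[ii)] if $b^+(X)=1$, then either $c_1(X,J)^2<0$ or $c_1(X,J)$ is a torsion class.
\end{enumerate}
The oriented manifold $\CP\#k\CPb$ has an almost complex structure with an automorphism of positive entropy if and only if $k\geq10$.
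\end{cor}
\begin{proof}
By Theorem \ref{formula}, $\lambda(f)>1$.

i) A unimodular lattice which is definite, or has rank at most $2$, has a finite isometry group.

ii) An isometry of a Lorentzian space with spectral radius $\lambda>1$ has two null eigenvectors, with eigenvalues of modulus $\lambda$ and $\lambda^{-1}$. Their orthogonal complement is negative definite, and it contains the invariant class $c_1(X,J)$.

On $\CP\#k\CPb$ we have $c_1\neq0$, because the manifold is not spin, and $c_1^2=2\chi+3\sigma=9-k$. So $k\geq10$. The converse is proved in \cite{bedford-kim} and \cite{mcmullen-rational}.
\end{proof}

\begin{rem}
Theorem \ref{formula} fails in dimension $6$, even for integrable structures. Let $\Gamma\subset SL(2,\C)$ be a cocompact lattice. Right translation by $\mathrm{diag}(2,1/2)$ is a well known automorphism of $\Gamma\backslash SL(2,\C)$ which has positive entropy and is isotopic to the identity.
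\end{rem}

\section{Vanishing of the Nijenhuis tensor}\label{nijenhuis}
In this section we study the Nijenhuis tensor $N_J$ of a structure with an automorphism $f$ of positive entropy. We use the classical principle that a non-zero invariant tensor forces a resonance between Lyapunov exponents (see e.g. \cite{feres-katok}). Recall that Ruelle's inequality reads $h_\mu(f)\leq2\min\{\chi^u,|\chi^s|\}$.

\begin{definition}
An ergodic measure $\mu$ of positive entropy is {\em exceptional} if it is carried by a countable union of smooth real hypersurfaces, the ratio $\chi^u/\chi^s$ is rational, and $h_\mu(f)\leq\min\{\chi^u,|\chi^s|\}$.
\end{definition}

\begin{theorem}\label{flat}
Let $\mu$ be an ergodic measure of positive entropy. Then $N_J$ vanishes on the support of $\mu$. If $\mu$ is not exceptional, then $N_J$ vanishes to infinite order along the stable and unstable manifolds of $\mu$-almost every point.
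\end{theorem}
\begin{proof}
The order of vanishing of $N_J$ is $f$-invariant, so it is equal to a constant $k$ almost everywhere. Assume that $k$ is finite. We claim that $k\geq1$ and that $\mu$ is exceptional.

At almost every $x$, the leading Taylor term of $N_J$ is a non-zero homogeneous polynomial $N_x$ of degree $k$ on $T_xX$. Its values are skew-symmetric maps $T_xX\times T_xX\to T_xX$ which are antilinear in each variable. Hence $N_x$ is determined by
$$
N_x(v)(e^u,e^s)=P^u(v)\,e^u+P^s(v)\,e^s\,,
$$
where $e^u\in E^u$ and $e^s\in E^s$ are unit vectors. Replacing $f$ by $f^{-1}$ if necessary, we find $p+q=k$ such that the part of $P^u$ of real degrees $p$ on $E^u$ and $q$ on $E^s$ is non-zero on a set of positive measure. Let $\Phi(x)$ be the maximum modulus of this part on the product of the unit circles. The map $df$ is conformal on $E^u$ and $E^s$, with factors $m_u$ and $m_s$. The invariance of $N_J$ gives
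$$
\Phi(x)=m_u(x)^p\,m_s(x)^{q+1}\,\Phi(f(x))\,.
$$
By Poincar\'e recurrence and the ergodic theorem,
$$
p\,\chi^u+(q+1)\chi^s=0\,.
$$
Thus $k\geq p\geq1$ and $\chi^u/\chi^s$ is rational.

Fix a finite atlas and consider the partial derivatives of order $k-1$ of the components of $N_J$. These finitely many functions vanish almost everywhere. Since $p\geq1$, at almost every point one of them has non-zero differential on $E^u$. So $\mu$ is carried by countably many smooth hypersurfaces, and its conditional measures on unstable manifolds are carried by countably many smooth curves. By F. Ledrappier and L.-S. Young \cite{ledrappier-young}, $h_\mu(f)$ is $\chi^u$ times the dimension of these conditional measures. Hence $h_\mu(f)\leq\chi^u$. If $q\geq1$, the same argument gives $h_\mu(f)\leq|\chi^s|$. If $q=0$, then $|\chi^s|=p\chi^u\geq h_\mu(f)$. This proves the claim, and with it the first assertion.

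Suppose now that $\mu$ is not exceptional, so that $N_J$ vanishes to infinite order on the support $Z$ of $\mu$. Let $x$ be a point whose forward orbit approaches $Z$ exponentially fast. The derivatives of $f^{\pm n}$ of any fixed order grow at most exponentially, and $N_J=(f^n)^*N_J$. So for every $j$ there is $B_j$ such that, by Taylor's formula,
$$
|\nabla^jN_J(x)|\leq B_j^n\max_{i\leq j}|\nabla^iN_J(f^nx)|\leq C_{j,l}\,B_j^n\,\mathrm{dist}(f^nx,Z)^l
$$
for all $n,l\geq1$. Taking $l$ large and letting $n\to\infty$, we get $\nabla^jN_J(x)=0$. This applies to the points of the stable manifolds. For the unstable ones we use $f^{-1}$.
\end{proof}

\begin{cor}
Suppose that $f$ has an ergodic measure $\mu$ of positive entropy which is not exceptional. If $J$ is real analytic, or if the stable manifold of $\mu$-almost every point is dense, then $J$ is integrable.
\end{cor}

\begin{rem}
Exceptional measures cannot be ruled out by an argument near their support. Let $M\in SL(2,\Z)$ have eigenvalues $c>1$ and $c^{-1}$. It acts on $\C^2/\Z^2$ by $(z,w)\mapsto(cz,c^{-1}w)$, in the coordinates given by a real eigenbasis. It preserves the almost complex structure with $(1,0)$-forms
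$$
dz+(\operatorname{Im}z)^2\,d\overline w\,,\qquad dw\,.
$$
The Haar measure of the real torus has entropy $\log c$, and $N_J$ vanishes only to first order on this torus. We do not know whether this can happen on a compact $4$-manifold.
\end{rem}

\section{Non-integrable examples}\label{examples}
In this section we show that Cantat's classification does not extend to almost complex manifolds. We call a fixed point of $f$ {\em toric} if it is the center of a coordinate ball in which $J$ is standard and $f$ is an element of the diagonal torus $\T^2\subset U(2)$. C. McMullen constructed automorphisms of positive entropy with a Siegel disk, and hence with a toric fixed point, on certain K3 surfaces \cite{mcmullen-k3} and on certain blow-ups of $\CP$ \cite{mcmullen-rational}.

Let $e_1,e_2$ be the standard basis of $\Z^2$. Consider a cyclic sequence of vectors $v_i\in\Z^2$ in which each pair $(v_i,v_{i+1})$ either has determinant $1$ or is equal to $(e_2,e_1)$. We call these pairs {\em positive} and {\em negative}, respectively. Label the edges of a polygon $\Pi$, in order, by the $v_i$. Let $Y$ be the smooth $\T^2$-manifold obtained from $\Pi\times\T^2$ by collapsing, over each edge, the circle determined by its label (see \cite{orlik-raymond}). The fixed points of $Y$ correspond to the pairs $(v_i,v_{i+1})$.

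At a positive fixed point there is a chart $(z_1,z_2)$ in which $v_i$ rotates $z_1$ and $v_{i+1}$ rotates $z_2$. All these charts induce the same orientation of $\Pi\times\T^2$, and we give $Y$ this orientation. When there are no negative pairs, invariant almost complex structures on $Y$ were constructed by M. Masuda \cite{masuda} and A. Kustarev \cite{kustarev}. We need a relative version of their construction.

\begin{prop}\label{sum}
Let $f$ be an automorphism of $(X,J)$ with a toric fixed point. Suppose that the sequence has at least one positive pair and has $k\geq1$ negative pairs. Then the connected sum of $Y$ and $k$ copies of $X$ has an almost complex structure with an automorphism $f'$, such that $h(f')=h(f)$ and $f'$ has a toric fixed point.
\end{prop}
\begin{proof}
At a negative fixed point take the chart in which $e_1$ rotates $z_1$ and $e_2$ rotates $z_2$. The two edges occur here in the reverse order, so this chart reverses the orientation. The inversion $z\mapsto z/|z|^2$ reverses it again and commutes with $\T^2$. Let $Y'$ be the complement in $Y$ of the negative fixed points. We define an invariant almost complex structure on the ends of $Y'$ by pulling back $J_0$ by the inversion. Near the positive fixed points we use their charts. We claim that this structure extends invariantly to $Y'$.

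Over an interior point of the edge labeled $v_i$, the tangent space splits under the circle $v_i$ as $\R^2\oplus\C$. An invariant complex structure preserves this splitting and is $\pm i$ on the second summand. Those which are $+i$ there and induce the given orientation form a contractible set. The structures already defined near both ends of the edge belong to this set. So we can extend invariantly over the edges, and then over a neighborhood of $\partial\Pi$.

What remains is the product of $\T^2$ and a disk. An invariant structure on it, compatible with the orientation, is a map from the disk to $GL^+(4,\R)/GL(2,\C)$. This space is homotopy equivalent to $S^2$, so it is simply connected and the boundary values extend. This proves the claim.

Let $f$ act near its toric fixed point as $\tau\in\T^2$. We remove a small ball around this point from each copy of $X$, and we glue the complement to an end of $Y'$ along a spherical shell, by a homothety. The gluing is holomorphic and $\T^2$-equivariant. Hence the map $f'$ which is $f$ on the copies of $X$ and $\tau$ on $Y'$ is an automorphism. The positive fixed points of $Y$ are toric for $f'$. Finally, the entropy on a finite union of closed invariant sets is the largest of the entropies on these sets. The map $\tau$ has zero entropy, both on $Y$ and on the ball we removed. So $h(f')=h(f)$.
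\end{proof}

\begin{theorem}\label{realization}
There is an integer $b_0$ with the following property. For $b\geq b_0$, the oriented manifold $a\CP\#b\CPb$ has an almost complex structure with an automorphism of positive entropy if and only if $a$ is odd. Such structures also exist on $K3\#2s(S^2\times S^2)$ for every $s\geq0$. For $a\geq3$ and $s\geq1$, these oriented manifolds are neither symplectic nor complex.
\end{theorem}
\begin{proof}
Consider a sequence $v_0=e_1,v_1,\ldots,v_m,v_{m+1}=e_2$ whose only negative pair is $(v_{m+1},v_0)$. The spheres over the edges $v_1,\ldots,v_m$ form a basis of $H_2(Y;\Z)$. Consecutive spheres meet once, and their self-intersections $s_i$ are given by $v_{i-1}+v_{i+1}+s_iv_i=0$. By \cite{orlik-raymond}, $Y$ is a connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. So the intersection form identifies $Y$ in the following cases:
$$
\begin{array}{lll}
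v_1,\ldots,v_m & s_1,\ldots,s_m & Y\\[3pt]
(1,1) & -1 & \CPb\\
(-1,1),\,(1,-2) & 2,\,1 & 2\CP\\
(0,1),\,(-1,0),\,(0,-1),\,(1,0)\qquad & 0,\,0,\,0,\,0\qquad & 2(S^2\times S^2)\,.
\end{array}
$$
We start from one of McMullen's rational surfaces, diffeomorphic to $\CP\#b_0\CPb$, or from one of his K3 surfaces. Repeated application of Proposition \ref{sum} gives all the required automorphisms. Conversely, $b^+$ is odd on every simply connected compact almost complex $4$-manifold.

By C. Taubes \cite{taubes}, a connected sum of two $4$-manifolds with $b^+>0$ is not symplectic. A simply connected compact complex surface is K\"ahler. This proves the last assertion.
\end{proof}

By Freedman's classification \cite{freedman} we obtain the following.

\begin{cor}
Every compact simply connected almost complex $4$-manifold which is not spin and has $b^-\geq b_0$ is homeomorphic to one with an automorphism of positive entropy.
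\end{cor}

\begin{ex}
The sequence $e_1,e_2,e_1,e_2$ has two negative pairs and gives $Y=S^2\times S^2$. Starting from a K3 surface, we get an automorphism $f'$ of $K3\#K3\#(S^2\times S^2)$ for which $\lambda(f')>1$ is an eigenvalue of multiplicity two. On a K\"ahler surface this eigenvalue is always simple, by the Hodge index Theorem.
\end{ex}

\begin{ex}
Positive entropy does not imply integrability even when $J$ is tamed. Let $X$ be one of McMullen's K3 surfaces. In the Siegel disk, away from the axes, put $w_j=\log z_j=x_j+i\theta_j$. Let $\phi(x_1,x_2)$ be a non-zero smooth function with compact support in this region. Define $J_\epsilon$ there by the $(1,0)$-forms
$$
\alpha^1=dw_1+\epsilon\,\phi\,d\overline w_2\,,\qquad\alpha^2=dw_2\,,
$$
and let $J_\epsilon$ be the original complex structure elsewhere. These forms are $\T^2$-invariant, so $f$ is an automorphism of $J_\epsilon$. For small $\epsilon\neq0$ a K\"ahler form of $X$ tames $J_\epsilon$. But $J_\epsilon$ is not integrable, because
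$$
d\alpha^1\wedge\alpha^1\wedge\alpha^2=\frac{\epsilon}{2}\,\frac{\partial\phi}{\partial x_1}\,d\overline w_1\wedge d\overline w_2\wedge dw_1\wedge dw_2
$$
does not vanish identically.
\end{ex}

\end{document}
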